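\documentclass[12pt]{amsart}
\usepackage{times,fullpage,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\He}{\mathsf{T}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\hAut}{\operatorname{hAut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Homotopy invariance of Miller--Morita--Mumford classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In fibre dimension at least seven, a rational Miller--Morita--Mumford class of smooth oriented bundles extends to
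fibrations exactly when it is the fibre integral of a linear combination of a Hirzebruch $L$-class and a power of the
Euler class. There is no restriction on the degree of the class.

The weaker requirement of invariance under fibre homotopy equivalences between smooth bundles leaves room for at most
one further class in each degree, and for none in degrees up to the fibre dimension minus four.
\end{abstract}

\maketitle

\section{Introduction}

In 1965, Kahn~\cite{Kahn} proved that the multiples of the signature are the only rational combinations of Pontryagin
numbers that are invariants of the oriented homotopy type. For a family of manifolds the place of the characteristic
numbers is taken by the generalized Miller--Morita--Mumford classes, and the corresponding problem is to decide which
of these are characteristic classes of the underlying fibration. We solve this problem, in all degrees, for fibres of
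dimension at least seven. The solution involves a functional equation for the $L$-class, treated in
Theorem~\ref{t:rigid} below by means of modular symbols.

\section{Solution of the problem for families}

All manifolds are smooth, closed, connected and oriented, all bundles and equivalences respect orientations, and
cohomology has rational coefficients. For a smooth bundle $\pi\colon E\to B$ with $d$-dimensional fibres and a
homogeneous class $c\in H^*(BSO(d))$ of degree at least $d$, the Miller--Morita--Mumford class is the fibre integral
$$
\kappa_c(E)=\pi_!\,c(T_vE)\in H^{\deg c-d}(B) \ .
$$
We say that $\kappa_c$ \emph{extends to fibrations} if for every oriented homotopy type $X$ of $d$-manifolds there is a
class in $H^*(B\hAut^+(X))$ whose value on each smooth bundle with fibre of type $X$ is $\kappa_c$. Here $\hAut^+$ is
the monoid of orientation-preserving self-equivalences. Let $L_k$ be the Hirzebruch class of degree $4k$, and $e$ the
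Euler class, which is zero for odd $d$.

\begin{thm}\label{t:main}
For $d\geq 7$, the class $\kappa_c$ extends to fibrations if and only if $c$ is a linear combination of a class $L_k$
and a power of $e$.
\end{thm}

The sufficiency is known. For even $d$ the class $\kappa_{L_k}$ is a characteristic class of the local system formed by
the middle cohomology of the fibres with its intersection form~\cite{At}, and for odd $d$ it vanishes~\cite{EbV}.
Hebestreit, Land, L\"uck and Randal-Williams~\cite{HLLR} extended the vertical Euler class to oriented fibrations with
Poincar\'e fibre, and the resulting classes $\kappa_{e^j}$ were studied by Prigge~\cite{Pr}. Our task is to show that
there are no others.

A class that extends to fibrations is a \emph{fibre homotopy invariant}: it takes the same value on any two smooth
bundles that are fibre homotopy equivalent. Most of our argument uses only this weaker property. Let $s_k$ be the sum
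of the $2k$-th powers of the Pontryagin roots.

\begin{thm}\label{t:pairs}
If $d\geq 7$ and $\kappa_c$ is a fibre homotopy invariant, then $c$ is a linear combination of a class $L_k$, a power of
$e$, and a class $s_k$. If moreover $\kappa_c$ has degree at most $d-4$, then $s_k$ does not occur.
\end{thm}

In degree zero this is Kahn's theorem. The closest earlier results in positive degrees are those of Krannich, Kupers
and Randal-Williams~\cite{KKR} and of Frenck~\cite{Fr}, who constructed fibre homotopy trivial bundles over spheres
with non-zero Pontryagin numbers. They compare smooth bundles with block bundles, for which see also~\cite{BM}, and this
requires a base of smaller dimension than the fibre. For fixed $d$, only finitely many degrees are reached in this way.
We shall work over tori and over the bases of surface bundles instead.

For $d\leq 3$ every class is of the form given in Theorem~\ref{t:main}. We do not settle the fibre dimensions $4$, $5$
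and $6$.

\section{Bundles over tori}

Put $n=[d/2]$, and let $\PP_n$ be the ring of symmetric polynomials in $z_1^2,\ldots,z_n^2$. An element has
\emph{weight} $k$ if it is homogeneous of degree $2k$ in the $z_i$. The ring $H^*(BSO(d))$ is $\PP_n$ for odd $d$, and
$\PP_n\oplus e\PP_n$ with $e=z_1\cdots z_n$ for even $d$. We have
$$
L=\sum_k L_k=\prod_i z_i\coth z_i=\exp\sum_{j\geq 1}\lambda_js_j \ , \qquad z\coth z=\sum_{j\geq 0}\ell_jz^{2j} \ ,
$$
and all $\lambda_j$ and $\ell_j$ are non-zero, being non-zero multiples of the Bernoulli numbers $B_{2j}$.

For a bundle $E$ over a manifold write $P[E]=\langle P(T_vE),[E]\rangle$. By a \emph{pair} we mean two fibre homotopy
equivalent smooth bundles over a torus. Composing with a projection $T^b\to T^{b-i}$ turns a pair into a pair whose
fibre dimension is larger by $i$, and does not change the numbers $P[E]$ for polynomials $P$ in the Pontryagin classes.

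Choose $\omega\in H^2(T^{2m};\Z)$ with $\omega^m\neq 0$. For a manifold $M$ with a circle action let $E(M)\to T^{2m}$
be associated with the circle bundle of Chern class $\omega$. If the fixed points are isolated and $\deg c=\dim E(M)$,
then by localization $c[E(M)]$ is $\omega^m[T^{2m}]$ times the sum of the values of $c/e$ at the weights of the fixed
points.

Let $\C P^2(a,b)$ be the projective plane with the action of weights $0$, $a$, $a+b$ on the homogeneous coordinates.
Its localization sum for $P\in\PP_2$ is
$$
DP(a,b)=\frac{P(a,a+b)}{a(a+b)}+\frac{P(a+b,b)}{(a+b)b}-\frac{P(a,b)}{ab} \ .
$$
This is a polynomial, invariant under permutations of $a$, $b$ and $-a-b$. One finds $DL=1$, and
\begin{equation}\label{eq:Ds}
Ds_k(a,b)=\frac{(a+b)^{2k+1}-a^{2k+1}-b^{2k+1}}{ab(a+b)} \ .
\end{equation}
For $P\in\PP_n$ we define $DP(a,b;z_3,\ldots,z_n)$ by applying $D$ to the first two variables, and we put
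$$
\bar DP=DP-DP|_{a=b=0} \ .
$$

The following lemma says, in effect, that differences of fibre homotopy equivalent bundles form an ideal. The use of
projective bundles over tori as generators is taken from Kotschick's work on Chern and Pontryagin numbers~\cite{Ko}.
Products with surface bundles, and the transfer of circles from the base to the fibre, were used by Ebert~\cite{Eb}.

Let $d\geq 7$. Take $d_0\in\{7,8\}$ of the same parity as $d$, and $n_0=[d_0/2]$. Expand $P\in\PP_n$ as
$$
P=\sum_{\mu}P_{\mu}(z_1,\ldots,z_{n_0})\,m_{\mu}(z_{n_0+1}^2,\ldots,z_n^2) \ ,
$$
where $m_\mu$ is the monomial symmetric function of a partition $\mu$ with at most $n-n_0$ parts.

\begin{lem}\label{l:ideal}
Suppose that $P$ has weight $k$ with $4k\geq d$, and that $\kappa_P$ is a fibre homotopy invariant in fibre dimension
$d$. Then $P_\mu[E]=P_\mu[E']$ for every $\mu$ and every pair $(E,E')$ of fibre dimension $d_0$ over a torus of
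positive dimension.
\end{lem}

\begin{proof}
For $j\geq 1$, and for $a=2$ or $4\leq a\leq 4j$, there is a bundle $N$ of fibre dimension $a$ and total dimension $4j$
with $s_j[N]\neq 0$. For $a=2$ this is the non-vanishing of the classes of surface bundles, due to Miller and
Morita~\cite{Mi,Mo}. For $a\geq 4$ take $E(\C P^2(1,1))$ over $T^{4j-4}$, use~\eqref{eq:Ds}, and project to a smaller
torus.

Assume that the conclusion fails for $(E,E')$, and choose a partition $\mu=(\mu_1,\ldots,\mu_\rho)$ for which it fails,
with $\rho$ as large as possible. Let $N$ be a product of bundles $N_i$ as above with $j=\mu_i$. Then $E\times N$ has
dimension $4k$. Varying the fibre dimensions of the $N_i$ and projecting the base of $E$, we can give it every fibre
dimension from $d_0+2\rho$ to $4k$. The missing value $a=3$ causes no gap, because $E$ admits at least two consecutive
fibre dimensions. Since $d_0+2\rho\leq d\leq 4k$, we can arrange fibre dimension $d$, and obtain
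$$
0=P[E\times N]-P[E'\times N]=\sum_\nu\big(P_\nu[E]-P_\nu[E']\big)\,m_\nu[N] \ .
$$
Now $m_\nu[N]$ vanishes unless $\nu$ refines $\mu$, and $m_\mu[N]=\prod s_{\mu_i}[N_i]\neq 0$. By the choice of $\mu$
the sum has exactly one non-zero term, a contradiction.
\end{proof}

Pairs will come from sphere bundles. Let $S(w_1,\ldots,w_n)$ be the one-point compactification of $\C^n$ with the circle
action of weights $w_i$. For coprime positive integers $p$, $q$ choose positive $i$, $j$ with $jq-ip=1$. Petrie's
map~\cite{Pe}
$$
(\zeta_1,\zeta_2)\longmapsto(\bar\zeta_1^{\,i}\zeta_2^{\,j},\ \zeta_1^q+\zeta_2^p)
$$
is proper of degree one, and defines an equivariant map $S(p,q)\to S(1,pq)$. It induces fibre homotopy equivalences of
the associated bundles.

\begin{prop}\label{p:flex}
Let $d\geq 7$, and let $\kappa_c$ be a fibre homotopy invariant. After subtracting a multiple of a power of $e$, the
class $c$ becomes an element $P\in\PP_n$ with
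\begin{equation}\label{eq:shape}
\bar DP=\sum_{j\geq 0}F_j(a,b)\,(z_3\cdots z_n)^{2j}
\end{equation}
for certain polynomials $F_j$. If $d$ is odd, only the term $j=0$ occurs.
\end{prop}

\begin{proof}
For even $d$ write $c=P+eQ$. The localization sum of $S(w_1,\ldots,w_n)$ is $2Q(w_1,\ldots,w_n)$, so the suspensions of
Petrie's map give $Q(p,q,w_3,\ldots)=Q(1,pq,w_3,\ldots)$. This holds on a Zariski dense set, hence identically. Thus
$z_1$ and $z_2$ have the same exponent in every monomial of $Q$. By symmetry, $eQ$ is a multiple of a power of $e$. We
subtract it, and are left, for either parity of $d$, with a fibre homotopy invariant $\kappa_P$.

Let $R$ be one of the $P_\mu$. Since $\bar DP$ is symmetric in $z_3,\ldots,z_n$, it is enough to prove that
$\bar DR(a,b;x,y)$ depends on $x,y$ only through $xy$ if $d_0=8$, and that $\bar DR(a,b;x)$ does not depend on $x$ if
$d_0=7$. For $R$ of weight $w\leq 2$ these variables do not occur at all, so assume $w\geq 3$ and put $T=T^{4w-8}$. We
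write $\mathbf{x}$ for $(x,y)$ or $x$, and define a polynomial $G$ by
$$
G(\mathbf{x};v^2,t)=DR(2v,t-v;\mathbf{x}) \ .
$$
This is the fibre integral of $R$ over the projectivization of a vector bundle with Chern roots $-v$, $v$, $t$, the
remaining Pontryagin roots being $\mathbf{x}$.

Let the circle act on $\HH P^1$ through $\operatorname{diag}(\tau^\alpha,\tau^\beta)\in Sp(2)$, so that
$\HH P^1=S(\alpha-\beta,\alpha+\beta)$. The tautological bundle gives a complex bundle $V_0$ of rank two on
$E(\HH P^1)\to T$. Let $V$ be the sum of $V_0$ and a line bundle with Chern class $t\omega$, where $t\in\Z$. The class
$\sigma=-c_2(V_0)$ has fibre integral $\pm 1$ and satisfies $(\sigma-\alpha^2\omega^2)(\sigma-\beta^2\omega^2)=0$.
Therefore, up to a fixed sign and a power of $\omega$, the fibre integral of a polynomial in $\sigma$ is its divided
difference at $\alpha^2$ and $\beta^2$. For $\alpha=\beta$ this means its derivative at $\alpha^2$.

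Suppose $d_0=8$. Take $\alpha=pq+1$ and $\beta=pq-1$. Let $E$ be the projectivization of $V$, and $E'$ that of the
pullback of $V$ to $E(S(2p,2q))$ under Petrie's map, with any smooth structure on this vector bundle. The vertical
Pontryagin classes of the two sphere bundles come from $T$. So Lemma~\ref{l:ideal} says that
$G(2p,2q;\sigma,t)-G(2,2pq;\sigma,t)$ has the same value at $\sigma=\alpha^2$ and $\sigma=\beta^2$. By homogeneity and
Zariski density, for all complex numbers with $x'y'=xy$ the polynomial
$$
G(x',y';\sigma,t)-G(x,y;\sigma,t)
$$
has the same value at $\sigma=(x+y)^2/4$ and $\sigma=(x-y)^2/4$. Fix $\mathbf{x}'$ and $\mathbf{x}''$ with the same
product $\varepsilon\neq 0$, and let $(x,y)$ vary subject to $xy=\varepsilon$. It follows that
\begin{equation}\label{eq:diff}
G(\mathbf{x}';\sigma,t)-G(\mathbf{x}'';\sigma,t)
\end{equation}
is periodic in $\sigma$ with period $\varepsilon$, and hence independent of $\sigma$.

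Suppose $d_0=7$. For $x\in\Z$ let $S_x\to T$ be the fibrewise one-point compactification of the sum of a trivial real
line bundle and a complex line bundle with Chern class $x\omega$. The classifying space of the based self-maps of $S^3$
of degree one is simply connected and has finite homotopy groups. Multiplication by $N$ on $T$ acts on $H^i$ by $N^i$.
By obstruction theory, any two given bundles $S_{2v}$ and $S_{x'}$ therefore become fibre homotopy trivial after
pulling back by such a multiplication, which only rescales $\omega$. Take $\alpha=\beta=v$, and pull $V$ back along the
maps of degree one
$$
S_{x'}\times S^1\longrightarrow S_{2v}\times S^1\longrightarrow E(\HH P^1) \ ,
$$
given by a fibre homotopy equivalence and by the fibrewise collapse $S^3\times S^1\to S^4$. The two projectivizations
form a pair over $T\times S^1$, and Lemma~\ref{l:ideal} gives $\partial_\sigma G(x';v^2,t)=\partial_\sigma G(2v;v^2,t)$.
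So~\eqref{eq:diff} is again independent of $\sigma$, this time for arbitrary $\mathbf{x}'$ and $\mathbf{x}''$.

In both cases $DR(a,b;\mathbf{x}')-DR(a,b;\mathbf{x}'')$ is a function of $2t=a+2b$ alone. Being symmetric in $a$ and
$b$, it is constant. Thus $\bar DR(a,b;\mathbf{x}')=\bar DR(a,b;\mathbf{x}'')$, as required.
\end{proof}

\section{Hirzebruch classes versus cusp forms}

We now solve~\eqref{eq:shape}. The first step is elementary.

\begin{lem}\label{l:pent}
Let $P$ be as in Proposition~\ref{p:flex}, of weight $k$. By subtracting a multiple of $s_k$, and a multiple of
$e^{2k/n}$ if $d$ is even and $n$ divides $k$, one can achieve $\bar DP=0$.
\end{lem}

\begin{proof}
Fix $j$, and put $F=F_j$, $l=2j-1$ and $C=F(1,0)$. The polynomial $F$ is homogeneous of degree $2m$, where
$m=k-1-(n-2)j$, and we may assume $m\geq 1$. Let $R\in\PP_3$ be the coefficient of $(z_4\cdots z_n)^{2j}$ in $P$. As
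$DL_w(a,b;z)=\ell_{w-1}z^{2w-2}$, we can change $R$ by a multiple of an $L$-class so that $DR=F(a,b)z^{2j}$. The
symmetric function $f=R/z_1z_2z_3$ then satisfies
$$
f(a,a+b,z)+f(a+b,b,z)-f(a,b,z)=F(a,b)z^l \ .
$$
Put $t=a+b+z$. Add the instances of this identity at $(a,b,z)$, $(a+b,z,a)$ and $(a+b,z,b)$, and subtract the instance
at $(a,b,t)$. The left-hand side becomes $f(t,b,z)+f(a,t,z)+f(a,b,t)-f(a,b,z)$. Hence
$$
S(a,b,z)=F(a,b)(z^l-t^l)+F(a+b,z)(a^l+b^l)
$$
is symmetric in $a$, $b$ and $z$.

If $j\geq 1$, the equation $S(a,b,0)=S(a,0,b)$ reads
$$
F(a,b)\big(a^l+(a+b)^l\big)=C(a+b)^{2m}(a^l+b^l)+Ca^{2m}\big((a+b)^l-b^l\big) \ .
$$
Thus $C=0$ implies $F=0$. Evaluating at $(1,1)$, and differentiating with respect to $a$ at $(1,-2)$, we get
$$
F(1,1)=C\Big(1+\frac{2(4^m-1)}{2^l+1}\Big) \ , \qquad F(1,-2)=C\Big(1+\frac{2m(2^l-1)}{l}\Big) \ .
$$
These two values are equal by the symmetry of $F$. If $C\neq 0$, then $(4^m-1)/m=(4^l-1)/l$, so that $m=l$, which means
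$k=nj$. In that case $e^{2j}$ satisfies~\eqref{eq:shape} with the single term $F_j$, and with $F_j(1,0)=1$. Subtracting
$Ce^{2j}$ removes $F_j$.

If $j=0$, put $\Theta(a,b)=ab(a+b)F(a,b)$. Then $abztS=\Theta(a,b)+\Theta(a+b,z)$, and symmetry shows that this equals
$\Theta(b,z)+\Theta(a,b+z)$. Differentiating at $z=0$ gives $\partial_b\Theta(a,b)=C((a+b)^{2k}-b^{2k})$. Since
$\Theta(a,0)=0$, formula~\eqref{eq:Ds} shows that $F_0$ is a multiple of $\bar Ds_k$.
\end{proof}

It remains to find the kernel of $\bar D$.

\begin{thm}\label{t:rigid}
Let $n\geq 3$. If $P\in\PP_n$ has weight $k$ and $\bar DP=0$, then $P$ is a multiple of $L_k$.
\end{thm}

This is false for $n=2$. The class $P=p_2(p_1^2-4p_2)(4p_1^2-25p_2)$ satisfies $DP=0$, because $P(a,b)/ab$ is
proportional to the odd period polynomial of the cusp form of weight $12$. Such classes appear to have been overlooked
in the arXiv version of~\cite{Eb}, where the kernel for $\C P^2$-bundles is stated to be spanned by $L$-classes. We do
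not use that statement. We have to show that the cusp forms do not survive the passage to three variables.

\begin{proof}
It suffices to treat $n=3$. Indeed, write the coefficient of $\prod z_i^{2j_i}$ in $P$ as $\gamma_J\prod\ell_{j_i}$. The
case $n=3$ shows that $\gamma_J$ does not change when three entries of $J$ are altered without changing their sum, so
all $\gamma_J$ are equal. We may also assume $k\geq 2$, and, after subtracting a multiple of $L_k$, that $DP=0$.

For $r=2,3$ let $\WW_r$ be the space of functions $f=P/z_1\cdots z_r$, with $P\in\PP_r$ of weight $k$, such that
\begin{equation}\label{eq:three}
f(a,b,\ldots)=f(a,a+b,\ldots)+f(a+b,b,\ldots) \ .
\end{equation}
We must prove that $\WW_3=0$. To $f\in\WW_3$ we attach its residue $f_0=(z_3f)|_{z_3=0}\in\WW_2$.

Let $U$ be an oriented $\Q$-vector space of dimension $r$, with Steinberg module $\St(U)$, and let $A\subset U$ be a
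lattice. By Bykovskii's theorem~\cite{By,CP}, the group $\St(U)$ is generated by the apartment classes
$[v_1,\ldots,v_r]$ of bases of $A$, subject only to the following relations: the symbol is alternating, it is unchanged
by $v_i\mapsto -v_i$, and
$$
[v_1,v_2,\ldots]=[v_1,v_1+v_2,\ldots]+[v_1+v_2,v_2,\ldots] \ .
$$
Each $f\in\WW_r$ is symmetric, and odd in every variable. It therefore defines a homomorphism $\Phi^f_A$ from $\St(U)$
to the fraction field of $\Sym U$, sending the symbol of a basis of $A$ to $\pm f(v_1,\ldots,v_r)$, the sign being the
orientation of the basis.

Let $r=3$ and let $v\in A$ be primitive. Restricting cycles in the Tits building to the flags that begin with $\Q v$
gives a map $\partial_v\colon\St(U)\to\St(U/\Q v)$. It sends $[v_1,v_2,v]$ to $[v_1,v_2]$, and kills the symbols with no
entry on the line $\Q v$. For every $\theta\in\St(U)$, the function $\Phi_A^f(\theta)$ has at most a simple pole along
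$v=0$, and
\begin{equation}\label{eq:res}
\big(v\,\Phi^f_A(\theta)\big)\big|_{v=0}=\Phi^{f_0}_{A/\Z v}(\partial_v\theta) \ .
\end{equation}
Both assertions are immediate on the generators.

For a prime $p$ and $f\in\WW_r$ define the Hecke operator by
$$
\He_pf=\sum_A\Phi^f_A[z_1,\ldots,z_r] \ ,
$$
where $A$ runs over the sublattices of index $p$ in $\Z z_1\oplus\cdots\oplus\Z z_r$. The map $\sum\Phi_A^f$ is
$GL_r(\Z)$-equivariant up to the determinant. Hence $\He_pf$ is symmetric, odd in every variable, and
satisfies~\eqref{eq:three}. It is homogeneous of the same degree as $f$. By~\eqref{eq:res}, and its analogue for $r=2$,
its poles are simple and lie on the coordinate hyperplanes. So $\He_p$ preserves $\WW_r$. For $r=3$, the sublattices
containing $z_3$ correspond to the sublattices of index $p$ in $\Z z_1\oplus\Z z_2$. The other $p^2$ project onto
$\Z z_1\oplus\Z z_2$ and contain $pz_3$ as a primitive vector. Thus~\eqref{eq:res} gives
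$$
(\He_pf)_0=\He_pf_0+pf_0 \ .
$$
It follows that the residues of the elements of $\WW_3$ form a subspace of $\WW_2$ that is stable under all $\He_p$.

The coefficient of $a^{2k-3}b$ vanishes on this subspace. For if it equals $\gamma$ in $f_0$, then by symmetry the
coefficient of $z_3^{2k-3}$ in $f$ is $\gamma(z_1/z_2+z_2/z_1)$, and~\eqref{eq:three} gives $3\gamma=0$.

On the other hand, $\WW_2$ is spanned by its polynomial elements together with $g=L_k(a,b)/ab$. By the
Eichler--Shimura--Manin theorem~\cite{Ma}, taking odd period polynomials is a Hecke equivariant isomorphism from the
cusp forms of weight $2k$ for $SL_2(\Z)$ onto the polynomials in $\WW_2\otimes\C$. For an eigenform $\varphi$ the
coefficient of $a^{2k-3}b$ is a non-zero multiple of the value of its $L$-function at $2$, or, by the functional
equation, at $2k-2$. The Euler product converges absolutely there, so this coefficient is not zero. In $g$ the
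coefficient is $\ell_1\ell_{k-1}\neq 0$.

The function $g$ is an eigenvector as well; compare~\cite{Za}. To see this, sum $4\exp(-2v)$ over the non-zero points
$v$ of a lattice $A$ in a rational cone, counting points on the two edges with weight $1/2$. The result is additive
under subdivision, and equals $\coth v_1\coth v_2-1$ for the cone on a basis $v_1,v_2$ of $A$. So its part of degree
$2k-2$ is $\Phi_A^g$. A vector of $\Z^2$ lies in $p+1$ sublattices of index $p$ if it is divisible by $p$, and otherwise
in exactly one. Hence $\He_pg=(1+p^{2k-1})g$.

We have found an eigenbasis of $\WW_2\otimes\C$. Its systems of eigenvalues are pairwise distinct, by multiplicity one
and Hecke's bound for cusp forms. A non-zero stable subspace therefore contains a basis element, and on no basis element
does the coefficient of $a^{2k-3}b$ vanish. We conclude that all residues are zero.

Every $f\in\WW_3$ is thus a polynomial, and $\Phi^f_{\Z^3}$ is an $SL_3(\Z)$-equivariant map from $\St(\Q^3)$ to
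$\Sym^{2k-3}\Q^3$. By Borel--Serre duality~\cite{BS}, the space of such maps is dual to
$$
H^3\big(SL_3(\Z);(\Sym^{2k-3}\Q^3)^*\big) \ .
$$
The cohomology of $SL_3(\Z)$ with coefficients in an odd symmetric power of the standard representation, or of its dual,
is concentrated in degree two~\cite{BHHM}. (The inner cohomology vanishes because these representations are not
self-dual, and the Eisenstein cohomology lies in degree two.) Hence $f=0$.
\end{proof}

Proposition~\ref{p:flex}, Lemma~\ref{l:pent} and Theorem~\ref{t:rigid} together prove the first assertion of
Theorem~\ref{t:pairs}.

\section{The power sums}

None of the pairs used so far is distinguished by $s_k$. In low degrees this class is excluded by the method
of~\cite{KKR,Fr}, which we apply over a product of two spheres.

\begin{proof}[End of the proof of Theorem~\ref{t:pairs}]
The hypothesis on the degree says that $\max(7,2k+2)\leq d\leq 4k$. For the smallest such $d$ we find a fibre homotopy
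trivial bundle $E$ over a sphere, or a product of spheres, with $s_k[E]\neq 0$. Pulling back to a torus by a map of
degree one, and projecting, then deals with all larger $d$.

For $k=2$, $d=7$ there is such a bundle with fibre $\C P^2\times S^3$ over $S^1$, and for $k=3$, $d=8$ there is one with
fibre $\HH P^2$ over $S^4$. Indeed, the fibre homotopy trivial bundles constructed in~\cite{Fr,KKR} have
$p_1p_{k-1}\neq 0$, and no other non-zero Pontryagin number apart from $p_k$. Their signature is zero, so
$L=\exp\sum\lambda_js_j$ gives $s_k[E]\neq 0$.

For $k\geq 4$ let $M=S^{k+1}\times S^{k+1}$, with the standard classes $x_1,x_2\in H^{k+1}(M)$. The space
$X=\hAut(M)/\Diff(M)$ classifies smooth $M$-bundles with a fibre homotopy trivialization. Let $\widetilde X$ be its
analogue for block bundles. The fibre of $X\to\widetilde X$ is rationally $(2k-3)$-connected, by Morlet's lemma of
disjunction and~\cite{RW}; see~\cite{Fr}. By the surgery exact sequence, the normal invariant
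$\widetilde X\to\Map(M,G/O)$ embeds $\pi_b(\widetilde X)\otimes\Q$ in $\bigoplus_iH^{4i-b}(M)$ as the kernel of the
signature obstruction. The $i$-th component records the class $s_i$ of the total space.

Put $i_1=[k/2]$, $i_2=k-i_1$ and $b_\nu=4i_\nu-k-1$. Then $b_\nu\geq 2$ and $b_1+b_2=2k-2$. Let $u_\nu$ generate
$H^{b_\nu}(S^{b_\nu})$. There is an element $\alpha_\nu\in\pi_{b_\nu}(X)$ for which $s_{i_\nu}$ is a non-zero multiple
of $u_\nu x_\nu$ and all other $s_i$ vanish. The Whitehead product $[\alpha_1,\alpha_2]\in\pi_{2k-3}(X)$ maps to zero in
the $H$-space $\Map(M,G/O)$, so it has finite order. After passing to multiples, $\alpha_1\vee\alpha_2$ therefore extends
over $S^{b_1}\times S^{b_2}$. For the resulting bundle $E$ we have
$$
\sum_j\lambda_js_j=y_1+y_2+y \ ,
$$
where $y_\nu$ is a non-zero multiple of $u_\nu x_\nu$, and $y\in u_1u_2H^*(M)$. As $E$ is homotopy equivalent to a
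product of spheres, its signature $\lambda_ks_k[E]+y_1y_2[E]$ vanishes. Hence $s_k[E]\neq 0$.
\end{proof}

In high degrees we use two circle actions that cannot be told apart by rational homotopy theory.

\begin{prop}\label{p:circle}
On $M=5\C P^2\#5\overline{\C P^2}$ there are two circle actions with the following properties.
\begin{enumerate}
\item Their Borel fibrations over $BS^1$ are fibrewise rationally equivalent, by an equivalence of degree one.
\item For every $k\geq 3$ the two bundles $E(M)\to T^{4k-4}$ have different numbers $s_k[E(M)]$.
\end{enumerate}
\end{prop}

\begin{proof}
Start from the four effective actions
$$
\C P^2(4,51) \ , \qquad \C P^2(3,65) \ , \qquad \overline{\C P^2(5,39)} \ , \qquad \overline{\C P^2(33,52)} \ .
$$
Join them in a chain, by removing neighbourhoods $S^1\times D^3$ of free orbits and identifying the boundaries
equivariantly. A circle in a simply connected four-manifold is isotopic to a standard circle in a ball. So each gluing
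produces the connected sum of the two pieces with an $S^2$-bundle over $S^2$, and the result is diffeomorphic to $M$.
This is the first action. The second is its conjugate by an orientation-reversing diffeomorphism of $M$.

For a fixed point $x$ let $e_x$ be the product of its weights. For the first action these numbers are
$$
220,\ 2805,\ -204;\quad 204,\ 4420,\ -195;\quad -220,\ -1716,\ 195;\quad -2805,\ -4420,\ 1716 \ .
$$
This list is invariant under change of sign, so the second action has the same list.

The orbit space of each projective plane is $S^3$, and hence so is that of $M$. Let $N$ be a common multiple of all the
weights, and for either action let $Z$ be the quotient of $M$ by the subgroup of order $N$. The quotient circle acts
freely on $Z$ away from the twelve fixed points. It defines a principal bundle over the complement of twelve points in
$S^3$, whose Euler number on a small sphere around $x$ is $N/e_x$, up to a universal sign. These numbers determine the
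bundle, and $Z$ is obtained from its total space by adding one point at each end. Thus an orientation-preserving
homeomorphism of the orbit spaces that matches the numbers $e_x$ lifts to an equivariant orientation-preserving
homeomorphism of the two spaces $Z$. Both maps $M\to Z$ have degree $N$. They are rational equivalences, because the
finite group acts trivially on homology, and has a fixed point, so that $Z$ is simply connected. This proves~(1).

The two localization sums of $s_k$ are negatives of each other. For~(2) we therefore need
\begin{equation}\label{eq:neg}
Ds_k(4,51)+Ds_k(3,65)-Ds_k(5,39)-Ds_k(33,52)\neq 0 \ .
\end{equation}
Put $\xi=a^2+ab+b^2$ and $\eta=ab(a+b)$. The numbers $a+b$, $-a$, $-b$ are the roots of $z^3=\xi z+\eta$. By Newton's
formulae and~\eqref{eq:Ds}, the function $Ds_k$ is a non-zero polynomial in $\xi$ and $\eta^2$ with non-negative
coefficients. The four values of $(\xi,\eta)$ are
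$$
(2821,\,11220) \ , \quad (4429,\,13260) \ , \quad (1741,\,8580) \ , \quad (5509,\,145860) \ .
$$
As $2821+4429=1741+5509$, each monomial $\xi^i$ with $i\geq 2$ contributes a negative amount to~\eqref{eq:neg}, by
convexity. So does each monomial involving $\eta^2$, since its fourth value exceeds the sum of the first two. For
$k\geq 3$ no other monomials occur.
\end{proof}

A class that extends to fibrations is invariant under integral self-equivalences of the fibre. We shall deduce that it
is invariant under the rational equivalence just constructed. The bookkeeping with composition factors is modelled on
that of Kupers and Randal-Williams~\cite{KR}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:pairs} it only remains to show that $\kappa_{s_k}$ does not extend to fibrations when
$7\leq d\leq 2k+1$. Suppose that it does. Let $M$ be as in Proposition~\ref{p:circle}, and put $r=d-4$ and
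$H=H_2(M;\Q)$.

Let $\GG$ be the group of homotopy classes of self-equivalences of degree one of the rationalization $M_\Q$. Then $\GG$
is the rational orthogonal group $O(H)$. Indeed, the Quillen model of $M$ is the free Lie algebra on $x_1,\ldots,x_{10}$
and $y$, with $dy=\sum q_{ij}[x_i,x_j]$ for a non-degenerate matrix $q$, and every isometry extends to it. An
automorphism fixing the $x_i$ adds a cubic element to $y$. Every cubic element has the form $\sum q_{ij}[x_i,\beta_j]$,
so such an automorphism is $\exp[d,\vartheta]$ for a derivation $\vartheta$, and is homotopic to the identity.

Let $\BB$ be the universal cover of $B\hAut^+(M)$, and let $Y$ be the component of the constant maps in $\Map(T^r,\BB)$.
Pull the universal fibration back to $Y\times T^r$ and project to $Y$. This gives an oriented fibration with fibre
$M\times T^r$, and the assumed extension of $\kappa_{s_k}$ assigns to it a class $u\in H^{4k-d}(Y)$. The deck
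transformations of $\BB$ preserve the fibration, and hence fix $u$.

The space $Y$ is nilpotent of finite type, and rationalization commutes with the formation of these components of
mapping spaces~\cite{HMR}. So $\GG$ acts on $\BB_\Q$ and on $H^*(Y)$, compatibly with the deck transformations. Every
element of the integral orthogonal group $\Gamma\subset\GG$ is induced by a diffeomorphism~\cite{Wa}, so $u$ is fixed
by $\Gamma$. We claim that it is fixed by $\GG$.

Call a finite-dimensional $\GG$-module \emph{tame} if its composition factors are subquotients of tensor powers of $H$.
This property passes to subquotients, extensions, duals and tensor products. The groups $\pi_i(M)\otimes\Q$ are tame, by
the Quillen model. The Federer spectral sequences, starting from $H^*(M;\pi_*(M)\otimes\Q)$ and from
$H^*(T^r;\pi_*(\BB)\otimes\Q)$, show in turn that the homotopy groups of $\BB_\Q$ and of $Y_\Q$ have finite invariant
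filtrations with tame quotients. The Serre spectral sequences of the Postnikov tower of $Y_\Q$, refined by the lower
central series, then show that every $H^i(Y)$ is tame.

Let $W$ be the span of the $\GG$-orbit of $u$. It is spanned by finitely many classes $gu$, and each is fixed by the
group $g\Gamma g^{-1}$, which is commensurable with $\Gamma$. So a subgroup of finite index in $\Gamma$ acts trivially
on $W$. As $H$ has signature $(5,5)$, the Zariski closure of this subgroup contains $SO(H)$, by Borel's density
theorem~\cite{Bo}. By tameness, $SO(H)$ acts trivially on the composition factors of $W$, and hence unipotently on $W$.
But $SO(H)$ is generated by involutions: a product of two reflections is a product of two involutions of determinant
one, as one sees by inserting twice a reflection that commutes with both. Thus $SO(H)$ acts trivially on $W$. Since
$\GG=SO(H)\cdot\Gamma$, the claim follows.

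Finally, write $T^{4k-4}=T^{4k-d}\times T^r$. As $r\leq 2k-2$, we can choose $\omega$ so that it vanishes on $T^r$. The
two circle actions give maps $T^{4k-4}\to BS^1\to\BB$ that are null-homotopic on $T^r$, with adjoints
$f_1,f_2\colon T^{4k-d}\to Y$. These classify the two bundles $E(M)$, regarded as bundles of fibre dimension $d$ over
$T^{4k-d}$. By Proposition~\ref{p:circle}(1), the rationalizations of $f_1$ and $f_2$ differ by an element of $\GG$.
Hence $f_1^*u=f_2^*u$, and the two numbers $s_k[E(M)]$ agree. Since $k\geq 3$, this contradicts
Proposition~\ref{p:circle}(2), and Theorem~\ref{t:main} is proved.
\end{proof}

The last argument does not produce an integral fibre homotopy equivalence. We do not know whether, in every degree
above $d-4$, there are two fibre homotopy equivalent smooth bundles with different classes $\kappa_{s_k}$. Such examples
would remove $s_k$ from Theorem~\ref{t:pairs} altogether.

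\end{document}
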